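\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}

\title{Arithmetic functions along almost all strings of consecutive primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand\Z{\mathbf{Z}}
\newcommand\E{\mathbf{E}}
\newcommand\Ee{\mathcal{E}}
\newcommand\Aa{\mathcal{A}}
\newcommand\Qq{\mathcal{Q}}
\newcommand\Vv{\mathcal{V}}
\newcommand\uu{\mathbf{u}}
\newcommand\one{\mathbf{1}}
\newcommand\SL{\mathrm{SL}}
\newcommand\diff{\,\mathrm{d}}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
We show that the classical statistical laws for primes already hold along almost every string $p_n,\dots,p_{n+K-1}$ of consecutive primes, as soon as $K/\log n\to\infty$. On such a string, $\omega(p-1)$ and $\log\tau(p-1)$ are normally distributed, and the base-$g$ digit sums are equidistributed to every fixed modulus prime to $g-1$. These results come from unconditional estimates for primes in almost all intervals of length $H$, where $H/(\log X)^2\to\infty$. This is the range in which Selberg counted primes under the Riemann Hypothesis. For intervals of length $(\log X)^{2+\epsilon}$ we also prove a local limit theorem for digit sums, and we obtain cancellation for every periodic function that is sufficiently uncorrelated with products of additive and multiplicative characters.
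\end{abstract}

\maketitle

\section{Introduction}

Most theorems about consecutive primes assert that some configuration occurs. Shiu \cite{shiu} found arbitrarily long runs of consecutive primes in any coprime progression. Using the Maynard--Tao method \cite{maynard}, Pollack and Thompson \cite{PT} found arbitrarily long runs on which any one of $\phi(p-1)$, $\sigma(p-1)$, $\omega(p-1)$, $\tau(p-1)$ is monotone. They also answered Sierpi\'nski's questions, by finding runs on which the base-$g$ digit sum $s_g(p)$ is constant, increasing, or decreasing. Such arguments select special strings of primes. They do not tell us how these functions behave on a \emph{typical} string.

The answer is known if the string consists of all primes up to $X$. Halberstam \cite{halberstam} proved the Erd\H{o}s--Kac law for $\omega(p-1)$, and Mauduit and Rivat \cite{MR} solved Gelfond's problem on the distribution of $s_g(p)$ in residue classes. But $K$ consecutive primes near $X$ fill an interval of length only about $K\log X$, and very short intervals are poorly understood. Under the Riemann Hypothesis, Selberg \cite{selberg} showed that almost all intervals of length $H$ contain the expected number of primes when $H/(\log X)^2\to\infty$. The unconditional range obtained by Guth and Maynard \cite{GM} is $H\ge X^{2/15+\epsilon}$.

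Our purpose is to prove the theorems of Halberstam and of Mauduit--Rivat throughout Selberg's range, without any hypothesis. It turns out that the primes in an interval can be shown to be well distributed without being counted. Write $p_n$ for the $n$th prime and $\Phi$ for the standard normal distribution function.

\begin{thm}\label{thm:main}
Let $K=K(N)\le N$ satisfy $K/\log N\to\infty$. As $N\to\infty$, the string $p_n,\dots,p_{n+K-1}$ has the following properties for all but $o(N)$ indices $n\le N$.
\begin{enumerate}
\item[(i)] Let $f$ be $\omega$ or $\log\tau/\log 2$. Uniformly in $t$, the proportion of primes $p$ in the string with
\[ f(p-1)\le \log\log N+t\sqrt{\log\log N} \]
is $\Phi(t)+o(1)$.
\item[(ii)] Let $f$ be $\omega$ or $\tau$, and fix $k$. Each of the $k!$ strict orderings of the values $f(p-1)$ occurs on a proportion $1/k!+o(1)$ of the $k$-term subsequences of the string.
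\item[(iii)] Fix $g\ge2$ and $m$ with $\gcd(m,g-1)=1$. Each class modulo $m$ contains $s_g(p)$ for a proportion $1/m+o(1)$ of the primes in the string.
\end{enumerate}
\end{thm}

We deduce this from estimates for
\[ \Ee(f;H):=\frac{\log X}{XH}\int_X^{2X}\Big|\sum_{x<p\le x+H}f(p)\Big|\diff x. \]
For bounded $f$, the trivial estimate is $\Ee(f;H)\ll1$.

\begin{thm}\label{thm:EK}
Let $f$ be $\omega$ or $\log\tau/\log2$, and let $I_t$ be the indicator function of the integers $y$ with $f(y-1)\le\log\log X+t\sqrt{\log\log X}$. If $H\le X$ and $H/(\log X)^2\to\infty$, then $\Ee(I_t-\Phi(t);H)\to0$, uniformly in $t$.
\end{thm}

\begin{thm}\label{thm:gelfond}
For each $g\ge2$ there is a $c>0$ such that, for all real $\theta$ and all $1\le H\le X$,
\[ \Ee(e(\theta s_g);H)\ll_g\left(\frac{(\log X)^2}{H}\right)^{c}+(\log X)^{-c\|(g-1)\theta\|^2}. \]
\end{thm}

Sierpi\'nski's questions concern the exact values of $s_g(p)$, and the treatment in \cite{PT} rests on the local limit theorem of Drmota, Mauduit, and Rivat \cite{DMR}. That theorem also survives in very short intervals.

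\begin{thm}\label{thm:local}
Fix $g\ge2$, $\epsilon>0$, and $A$. Let $q=g^R$ satisfy $(\log X)^{2+\epsilon}\le q\le(\log X)^A$. Let $\pi_k(\ell)$ count the primes $p\in[kq,(k+1)q)$ with $s_g(p)=s_g(k)+\ell$, and let $\pi_k^*(\ell)$ count those with $p\equiv k+\ell\pmod{g-1}$. Put $\mu_g=\frac{g-1}2$ and $\sigma_g^2=\frac{g^2-1}{12}$. Then
\[ \sum_k\max_\ell\left|\pi_k(\ell)-\frac{(g-1)\pi_k^*(\ell)}{\sqrt{2\pi\sigma_g^2R}}\exp\Big(-\frac{(\ell-\mu_gR)^2}{2\sigma_g^2R}\Big)\right|=o\Big(\frac{X}{\sqrt R\,\log X}\Big), \]
where the sum is over the $k$ with $[kq,(k+1)q)\subset(X,2X]$.
\end{thm}

Our last theorem assumes no digital or additive structure.

\begin{thm}\label{thm:periodic}
For each $0<\epsilon<1$ there is a $c>0$ with the following property. Let $(\log X)^{2+\epsilon}\le q\le\exp(\sqrt{\log X})$, and let $f$ have period $q$, with $|f|\le1$. Suppose that
\[ \Big|\sum_{y\bmod qd}f(y)\chi(y)e\Big(\frac{\xi y}{qd}\Big)\Big|\le q^{-\epsilon}\cdot qd \]
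for every $d\le q^\epsilon$ composed of primes dividing $q$, every character $\chi\bmod qd$, and every integer $\xi$. Then $\Ee(f;q)\ll_\epsilon(\log X)^{-c}$.
\end{thm}

For prime $q$ only $d=1$ occurs. Weil's bound then shows that the sums of $e(\overline p/q)$, and of $\chi(p-1)$ for nonprincipal $\chi\bmod q$, cancel in almost all intervals of length $q$. The excluded functions correspond to the ``exceptional'' weights of Fouvry, Kowalski, and Michel \cite{FKM}.

We know of no earlier form of these theorems for intervals of length $X^{o(1)}$. For comparison, correlations of the primes with nilsequences are treated in \cite{MRSTT} for almost all intervals of length $X^{1/3+\epsilon}$, in the stronger sense that the nilsequence may vary with the interval. M\"ullner and Shubin \cite{MS} have recently extended the theorems of \cite{MR} and \cite{DMR} to several bases, for the full range $p\le X$.

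Our method does not reach bounded $K$. In particular, we do not prove that every ordering occurs at $k$ \emph{adjacent} primes. Nor do we treat $\phi$ and $\sigma$. The ratios $\phi(p-1)/p$ and $\sigma(p-1)/p$ are governed by the residue of $p$ to small moduli, and we obtain no cancellation for a Dirichlet character.

The proofs follow Vinogradov's method. The mean square of a bilinear sum over short intervals is a quadratic form on a graph, whose vertices are primitive vectors in $\Z^2$ and whose edges join vectors of small determinant. Once $H/(\log X)^2$ is large, this graph has large average degree even after its vertices have been sifted. We bound the form by a weighted count of $4$-cycles, and we convert that count into an average over $\SL_2(\widehat\Z)$. All of the cancellation comes from $f$, and no information about zeros of $L$-functions is used.

Several ingredients are borrowed. Traces on a graph of primitive vectors, and their evaluation by completing a vector to a unimodular matrix, appear in OpenAI's work \cite{OAI} on the large prime factors of $p-1$. We use no result of that paper. The truncation of digit sums goes back to \cite{MR}. Gowers norms of digital sequences were estimated by Konieczny \cite{konieczny} and applied to questions of distribution by Spiegelhofer \cite{spiegelhofer}. In \cite{MS} they are combined, as they are here, with a preliminary sieve that prevents logarithmic losses.

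\subsection*{Notation}
The letter $p$ denotes a prime, $X$ is large, $L=\log X$, and $\log_k$ is the $k$th iterate of the logarithm. We write $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. An element of $\Z$ or of $\widehat\Z=\prod_p\Z_p$ is \emph{$z$-rough} if no prime $p\le z$ divides it, and $\rho_z$ is the indicator of this property. Expectations $\E$ on compact groups refer to Haar measure. An expectation conditioned on a null event is taken to be $0$. The positive constant $c$ may change from line to line.

\section{Preliminaries}

\subsection{From intervals to strings}
For $H\le X$ and any function $r$,
\begin{equation}\label{eq:trivial}
\int_X^{2X}\Big|\sum_{x<y\le x+H}r(y)\Big|\diff x\le H\sum_{X<y\le3X}|r(y)|.
\end{equation}
The upper bound sieve gives, for $L\le H\le X$,
\begin{equation}\label{eq:pairs}
\#\{(p,p'):X<p,p'\le3X,\ |p-p'|\le H\}\ll XH/L^2.
\end{equation}
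By \eqref{eq:pairs} and Cauchy--Schwarz, a set of $x$ of measure $O(X/J)$ contributes $O(J^{-1/2})$ to $\Ee(f;H)$ when $f$ is bounded.

In proving Theorems \ref{thm:EK} and \ref{thm:gelfond} we may assume that
\begin{equation}\label{eq:range} L^2\le H\le2L^3. \end{equation}
There is nothing to prove for smaller $H$. For larger $H$, cut $(x,x+H]$ into equal pieces of length between $L^3$ and $2L^3$, and apply the results at $X$ and at $2X$.

\begin{proof}[Deduction of Theorem \ref{thm:main} from Theorems \ref{thm:EK} and \ref{thm:gelfond}]
Let $r$ be the indicator of the condition in (i) minus $\Phi(t)$, or else $e(js_g/m)$ with $m\nmid j$. We claim that
\begin{equation}\label{eq:strings} \sum_{n\le N}\Big|\sum_{0\le i<K}r(p_{n+i})\Big|=o(KN). \end{equation}
Fix $\epsilon>0$ and put $H=K^{1/2}(\log N)^{3/2}$. Cover $(\epsilon p_N,p_{2N}]$ by adjacent ranges $(X,2X]$. In each of them $H/L^2\to\infty$, so $\Ee(r;H)=o(1)$. Averaging over the starting point of a subdivision, we find disjoint intervals $I$ of length $H$ that contain all but $O(\epsilon N)$ of $p_1,\dots,p_{2N}$ and satisfy $\sum_I|\sum_{p\in I}r(p)|=o(N)$.

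If $\pi(I)$ is the number of primes in $I$, then \eqref{eq:pairs} gives $\sum_I\pi(I)^2\ll NH/\log N=o(KN)$. When $\pi(I)>0$, at most $K$ strings contain all of the primes of $I$, and at most $2\pi(I)$ strings contain some but not all of them. So the left side of \eqref{eq:strings} is $O(\epsilon KN)+o(KN)$. This proves the claim.

Markov's inequality now gives (iii), and also (i) for each fixed $t$. Uniformity in $t$ follows by monotonicity. For (ii), fix $J$ and cut the string into $J$ pieces of length $\lfloor K/J\rfloor$, ignoring the remainder. For almost all $n$, part (i) gives the same continuous limit law on every piece. Hence the $k!$ orderings are asymptotically equally frequent among subsequences whose terms lie in different pieces. The other subsequences form a proportion $O_k(1/J)$, and we let $J\to\infty$.
\end{proof}

\subsection{A form of the Kubilius model}
Let $G$ be either the additive group or $\SL_2$. We say that a finite set $\Aa\subset G(\Z)$ is \emph{equidistributed with error $E$} if, for every $d\ge1$, every class in $G(\Z/d\Z)$ contains $\#\Aa/\#G(\Z/d\Z)+O(E)$ elements of $\Aa$. The next lemma is a version of the classical argument of Kubilius \cite{kubilius}.

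\begin{lem}\label{lem:model}
Let $z$ and $s$ be sufficiently large, and let $q$ have no prime factor exceeding $z$. Let $P_1,P_2$ be integer polynomials on $G$ whose product vanishes on a proportion at most $24/p$ of $G(\Z/p\Z)$, for each $100<p\le z$. Let $\Psi$ be a function on $G(\widehat\Z)$, with $|\Psi|\le1$, that is determined by $\gamma\bmod q$, the set of primes $p\le z$ dividing $P_2(\gamma)$, and the residues of $\gamma$ modulo those primes. If $\Aa$ is equidistributed with error $E$, then
\[ \sum_{\gamma\in\Aa}\rho_z(P_1(\gamma))\Psi(\gamma)=\#\Aa\cdot\Big(\E[\rho_z(P_1)\Psi]+O\big(e^{-s}\,\E[\rho_z(P_1)]\big)\Big)+O(Eq^3z^{8s}). \]
\end{lem}

\begin{proof}
We may assume that every prime up to $100$ divides $q$. We use the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} in the following form. Suppose a set is sifted by some primes in $(100,z]$, and that $Y\nu(k)+r_k$ of its elements are removed by every sifting prime dividing $k$, where $\nu$ is multiplicative and $0\le\nu(p)\le24/p$. Then the number of survivors is
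\[ Y\prod_p(1-\nu(p))\,(1+O(e^{-s}))+O\Big(\sum_{k\le z^s}|r_k|\Big). \]

Partition the event $\rho_z(P_1)=1$ into atoms, by specifying the product $d$ of the primes $p\le z$ with $p\nmid q$ and $p\mid P_2(\gamma)$, together with $\gamma\bmod qd$. Then $\Psi$ is constant on each atom. An atom is obtained from one class modulo $qd$ by sifting out the zeros of $P_1P_2$ modulo the remaining primes up to $z$. Here $r_k\ll Ek^3$. So an atom of probability $\alpha$ contains
\[ \alpha\,\#\Aa\,(1+O(e^{-s}))+O(Ez^{4s}) \]
elements of $\Aa$. At most $q^3z^{4s}$ atoms have $d\le z^s$. The same formula holds for the whole event, with error $O(Eq^3z^{4s})$, as we see by sifting $P_1$ in each class modulo $q$.

Conditionally on $\rho_z(P_1)=1$, the events $p\mid d$ are independent and have probabilities $O(1/p)$. Thus $d^{1/\log z}$ has bounded conditional mean, and $d>z^s$ has conditional probability $O(e^{-s})$. By subtraction, the number of elements of $\Aa$ in atoms with $d>z^s$ also lies within the stated errors.
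\end{proof}

\subsection{Clusters of lattice points}
Let $M,N$ be integers with $2\le H\le M\le N$. A \emph{vertex} is a primitive vector $u=(m,n)\in[M,2M)\times[N,2N)$, viewed as a column. For $r\le4$, an \emph{$r$-cluster} is a tuple $\uu=(u_1,\dots,u_r)$ of distinct vertices whose determinants
\[ h_{ij}:=\det(u_i,u_j)=m_in_j-m_jn_i \]
satisfy $|h_{ij}|\le8H$. Note that $h_{ij}\ne0$ for $i\ne j$. The vertex $u_i$ and the integer $h_{ij}$ determine $u_j$ up to multiples of $u_i$, and hence determine it uniquely. So for each $i$,
\begin{equation}\label{eq:root}
\text{at most $MN$ clusters have prescribed values of $h_{ij}$ for all $j\ne i$.}
\end{equation}

There is a unique matrix $\gamma=\left(\begin{smallmatrix}m&m^*\\n&n^*\end{smallmatrix}\right)\in\SL_2(\Z)$ with first column $u_1$ and with $0\le m^*<m$. The \emph{shape} of $\uu$ is the tuple of vectors $\gamma^{-1}u_j=(k_j,h_{1j})$. Since $m_j=k_jm+h_{1j}m^*$, we have $|k_j|\le|h_{1j}|+2$. Thus there are $O(H^6)$ shapes.

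\begin{lem}\label{lem:equi}
The matrices $\gamma$ belonging to the clusters of a given shape are equidistributed with error $M^2+HN\log M$.
\end{lem}

\begin{proof}
The conditions $0\le m^*<m$ and $M\le m_j<2M$ confine the top row to the primitive points of a convex polygon $\Omega\subset[0,2M]^2$. Given the top row, the possible bottom rows are $(n_0,n_0^*)+t(m,m^*)$ with $t\in\Z$. Since $n_j=(m_jn+h_{1j})/m$, the conditions $N\le n_j<2N$ place $t$ in an interval of length $\ell(m,m^*)+O(1)$, where
\[ \ell:=N\max\Big\{0,\ \min_j\frac2{m_j}-\max_j\frac1{m_j}\Big\}. \]
On $\Omega$, the function $\ell$ is $O(N/M)$ and has Lipschitz constant $O(HN/M^2)$.

A class in $\SL_2(\Z/d\Z)$ prescribes the top row modulo $d$, and then prescribes $t$ modulo $d$. So it contains $d^{-1}\sum\ell+O(M^2)$ of our matrices, the sum being over the primitive points of $\Omega$ in one class modulo $d$. We detect primitivity by M\"obius inversion over the common divisors $k\le2M$ of $m$ and $m^*$. These are necessarily prime to $d$. For each $k$ we sum $\ell$ over a coset of $dk\Z^2$, and obtain $(dk)^{-2}\int_\Omega\ell+O(HN/k)$. As $\#\SL_2(\Z/d\Z)=d^3\prod_{p\mid d}(1-p^{-2})$, the count is
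\[ \frac{\int_\Omega\ell}{\zeta(2)\,\#\SL_2(\Z/d\Z)}+O(M^2+HN\log M). \]
Comparison with the case $d=1$ finishes the proof.
\end{proof}

The \emph{local model} of a cluster $\uu$ is the random tuple $(\gamma u_1,\dots,\gamma u_r)$, with $\gamma$ uniform in $\SL_2(\widehat\Z)$. Its law depends only on the shape. Within the local model we write $(m_i,n_i)$ for $\gamma u_i$; the determinants $h_{ij}$ are unchanged.

Modulo $p$, each coordinate vanishes with probability $1/(p+1)$. If $p$ divides no $h_{ij}$ with $i\neq j$, then two given coordinates vanish with probability $O(p^{-2})$. So the probability $V(\uu)$ that all $2r$ coordinates are $z$-rough satisfies
\[ V(\uu)\ll(\log z)^{-2r}\prod_{i<j}\Big(\frac{|h_{ij}|}{\phi(|h_{ij}|)}\Big)^8. \]
Each power of $h/\phi(h)$ has bounded mean. Hence \eqref{eq:root} and H\"older's inequality give
\begin{equation}\label{eq:V}
\sum_{\uu}V(\uu)^k\ll MNH^{r-1}(\log z)^{-2rk}\qquad(k=1,2).
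\end{equation}
Also, $m_in_j\equiv1\pmod p$ has probability at most $2/p$. Indeed, this probability is at most $(p-1)(2p-1)/(p^3-p)$ if $p\nmid h_{ij}$, and it equals $1/(p+1)$ otherwise.

Finally, let $B=(\gamma_{1a}\gamma_{2b})_{a,b}$ be the outer product of the rows of $\gamma$, so that $m_in_j=u_i^TBu_j$. Then $B\bmod q$ is uniformly distributed on the quadric
\begin{equation}\label{eq:quadric}
\Qq(q):=\{B\bmod q:\ \det B\equiv0,\ B_{12}-B_{21}\equiv1\},\qquad\#\Qq(q)=q^2\prod_{p\mid q}\Big(1+\frac1p\Big).
\end{equation}
To see this, note that modulo a prime power every such $B$ has a unit entry. It is therefore an outer product, whose two factors are unique up to scaling by a unit.

\subsection{A criterion for cancellation}
Call $f$ \emph{$(q,z)$-local} if $f(y)$ depends only on $y\bmod q$ and on the set of primes $p\le z$ dividing $y-1$. Such a function extends to $\widehat\Z$. For $u=(m,n)$ and $u'=(m',n')$, put
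\[ \psi(u,u'):=f(mn')\overline{f(m'n)}. \]
For an integer $h$ and a $4$-cluster $\uu$, with indices read modulo $4$, define
\begin{align*}
a(h)&:=\E\big[f(y+h)\overline{f(y)}\ \big|\ y(y+h)\text{ is $z$-rough}\big],\\
b(\uu)&:=\E\Big[\prod_{i=1}^4\psi(\gamma u_i,\gamma u_{i+1})\ \Big|\ \text{all eight coordinates are $z$-rough}\Big].
\end{align*}
The following proposition is our main tool.

\begin{prop}\label{prop:main}
Let $L^{-1/10}\le\delta\le\delta_0$, where $\delta_0$ is a small absolute constant, and put $z=X^{\delta^3}$. Let $L^2\le H\le e^{\sqrt L}$ and $q\le e^{\sqrt L}$, and let $f$ be $(q,z)$-local with $|f|\le1$. Suppose that, whenever $H\le M\le N$,
\begin{equation}\label{eq:hyp}
\sum_{0<|h|\le H}|a(h)|\le\eta H,\qquad\sum_{\uu}|b(\uu)|\le\eta MNH^3.
\end{equation}
Then $\Ee(f;H)\ll\delta+\delta^{-6}(\eta+L^2/H)^{1/16}$.
\end{prop}

\begin{proof}
We may assume that $\eta\le1$. Put $w=X^\delta$, $s=1/(20\delta)$, and $\kappa=1/\log z=\delta^{-3}/L$. Note that $z\ge\exp(L^{7/10})$ exceeds both $q$ and $H$.

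\emph{Decomposition.} Since $\log=\Lambda*1$, for $X<y\le3X$ we have
\[ \one_{y\text{ prime}}=\rho_w(y)-\sum_{\substack{mn=y\\m,n>w}}\frac{\Lambda(m)}L\rho_w(m)\rho_w(n)+r(y), \]
where $\sum_y|r(y)|\ll X/(\delta L^2)\ll\delta X/L$. Split the bilinear sum into $O(L)$ dyadic boxes $[M,2M)\times[N,2N)$, with $MN\asymp X$ and $M,N\ge w/2$. The total mass of each box is $O(X/(\delta L^2))$. There are $O(\delta^2L)$ boxes with $X^{-\delta^2}<N/M<X^{\delta^2}$. By \eqref{eq:trivial}, these boxes and $r$ together contribute $O(\delta)$ to $\Ee(f;H)$.

After interchanging the variables if necessary, each remaining box gives a function
\begin{equation}\label{eq:box}
C(y)=\sum_{\substack{mn=y\\M\le m<2M,\ N\le n<2N}}\alpha_m\beta_n,\qquad N\ge X^{\delta^2}M,
\end{equation}
where $\alpha$ and $\beta$ are bounded by $1$ and supported on $z$-rough integers. We treat $\rho_w$ and each $C$ by Cauchy--Schwarz and the identity
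\begin{equation}\label{eq:fejer}
\int_{-\infty}^{\infty}\Big|\sum_{x<y\le x+H}v(y)\Big|^2\diff x=H\sum_{y,y'}v(y)\overline{v(y')}\Big(1-\frac{|y-y'|}H\Big)_+.
\end{equation}

\emph{The term $\rho_w$.} Take $v=\rho_wf\one_{(X,3X]}$. For each difference $0<|h|\le H$, apply Lemma \ref{lem:model} to an interval of integers, with $w$ in place of $z$, $P_1=y(y+h)$, and $P_2=(y-1)(y+h-1)$. Conditioning at the primes in $(z,w]$ does not alter $a(h)$. This gives
\[ \sum_yv(y+h)\overline{v(y)}\ll\frac{|h|}{\phi(|h|)}\frac{X}{(\delta L)^2}\big(|a(h)|+e^{-s}\big)+X^{1/2}. \]
We sum over $h$ by Cauchy--Schwarz, and we bound the terms $y=y'$ by $O(X/(\delta L))$. The resulting contribution to $\Ee(f;H)$ is
\[ \ll(L/(\delta H))^{1/2}+\delta^{-1}(\eta^{1/4}+e^{-s/2}), \]
which is acceptable.

\emph{The bilinear terms.} Fix a box \eqref{eq:box} and take $v=Cf$. Writing $y=mn'$ and $y'=m'n$, we see that \eqref{eq:fejer} equals $HT$, where
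\[ T=\sum_{u=(m,n)}\ \sum_{u'=(m',n')}\alpha_m\overline{\beta_n}\cdot\overline{\alpha_{m'}}\beta_{n'}\cdot\psi(u,u')\Big(1-\frac{|\det(u,u')|}H\Big)_+. \]

If the determinant vanishes, then $(m,m',n,n')=(ki,kj,ti,tj)$ with $\gcd(i,j)=1$, and $i,j,k,t$ are all $z$-rough. The case $i=j=1$ gives $O(X\kappa^2)$ terms. Otherwise $i,j>z$, because $1/2<i/j<2$. For each $i<2M$ there are then $O(\kappa i)$ choices of $j$, $O(M/i)$ choices of $k$, and $O(\kappa N/i)$ choices of $t$. Summing over rough $i$, we find that the terms of determinant zero contribute $O(X\kappa^3L)$ to $T$.

In every other nonzero term $0<|\det(u,u')|<z$. As the coordinates are $z$-rough, $u$ and $u'$ are primitive. Let $\Vv$ be the set of vertices with $z$-rough coordinates. Let $\mathbf A$ be the Hermitian matrix indexed by $\Vv$ with zero diagonal and with off-diagonal entries $\psi(u,u')(1-|\det(u,u')|/H)_+$. If an entry is nonzero, then the slopes $m/n$ and $m'/n'$ differ by less than $H/N^2$.

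We apply Lemma \ref{lem:model} to the clusters of each shape, taking $P_1=\prod_im_in_i$. When $r=4$, we take $P_2$ to be the product of the eight factors $m_in_j-1$ with $i-j$ odd; otherwise we take $P_2=1$. The required local bounds were checked above. Lemma \ref{lem:equi} permits $E=X^{1-\delta^2}$. So the last error term in Lemma \ref{lem:model}, summed over all shapes, is
\[ \ll H^6q^3X^{1-\delta^2}z^{8s}\ll X^{1-\delta^2/2}, \]
which is negligible in what follows. Taking $\Psi=1$ and using \eqref{eq:V}, we see that the number $R_r$ of $r$-clusters within $\Vv$ satisfies
\begin{equation}\label{eq:Rr} R_r\ll XH^{r-1}\kappa^{2r}. \end{equation}

Now expand $\operatorname{tr}\mathbf A^4$ as a sum over closed walks. The slopes along a walk differ by at most $2H/N^2$, so all of its determinants are at most $8H$ in absolute value. The walks with a repeated vertex contribute $O(R_2+R_3)$. The others are $4$-clusters, and their factors $(1-|h_{i,i+1}|/H)_+$ depend only on the shape. Lemma \ref{lem:model} bounds their contribution by $O(\sum_{\uu}V(\uu)(|b(\uu)|+e^{-s}))$, apart from the negligible error. Using Cauchy--Schwarz with \eqref{eq:V} and \eqref{eq:hyp}, and noting that $H\kappa^2\ge H/L^2\ge1$, we get
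\begin{equation}\label{eq:trace}
\operatorname{tr}\mathbf A^4\ll XH^3\kappa^8\eta',\qquad\eta':=L^2/H+\eta^{1/2}+e^{-s}.
\end{equation}

Let $\Vv_i$ consist of the elements of $\Vv$ with slope in $[iH/N^2,(i+1)H/N^2)$. The corresponding block $\mathbf A_{i,i+j}$ vanishes unless $|j|\le1$. Write $\|\cdot\|_4$ for the Schatten $4$-norm, which dominates the operator norm. For each $j$,
\[ \sum_i\|\mathbf A_{i,i+j}\|_4^4\le\|\mathbf A\|_4^4=\operatorname{tr}\mathbf A^4. \]
Indeed, the matrix formed by these blocks is $\int_0^1e(jt)D_t\mathbf AD_t^{-1}\diff t$, where the unitary $D_t$ acts by $e(it)$ on the coordinates in $\Vv_i$. Moreover, $\sum_i\#\Vv_i=R_1$ and $\sum_i(\#\Vv_i)^2\le R_1+R_2$. By H\"older's inequality, the terms of nonzero determinant contribute at most
\begin{align*}
\sum_{|j|\le1}\sum_i(\#\Vv_i\,\#\Vv_{i+j})^{1/2}\|\mathbf A_{i,i+j}\|_4
&\le3\Big(\sum_i(\#\Vv_i)^{4/3}\Big)^{3/4}\|\mathbf A\|_4\\
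&\le3R_1^{1/2}(R_1+R_2)^{1/4}\|\mathbf A\|_4
\end{align*}
to $T$. By \eqref{eq:Rr} and \eqref{eq:trace}, this is $O(XH\kappa^4\eta'^{1/4})$. That bound also absorbs $X\kappa^3L$.

Each box therefore contributes $\ll L(T/(XH))^{1/2}\ll L\kappa^2\eta'^{1/8}$ to $\Ee(f;H)$. The $O(L)$ boxes together contribute $O(\delta^{-6}\eta'^{1/8})$. Since $\delta^{-6}e^{-s/8}\ll\delta$, the proposition follows.
\end{proof}

For periodic $f$ the conditioning can be dropped. Let $a_0(h)$ and $b_0(\uu)$ denote the unconditioned expectations.

\begin{cor}\label{cor:periodic}
Let $H$ and $q$ be as in Proposition \ref{prop:main}. Let $f$ have period $q$, with $|f|\le1$, and let it vanish on the integers not prime to $q$. If \eqref{eq:hyp} holds for $a_0$ and $b_0$, then
\[ \Ee(f;H)\ll\big((q/\phi(q))^9\eta+L^2/H+1/L\big)^{1/112}. \]
\end{cor}

\begin{proof}
Only the conditioning at primes dividing $q$ affects the expectations, and the integrands vanish unless the conditions at those primes hold. If these conditions can be met, their probability is $\gg\prod_{p\mid q,\,p>100}(1-8/p)\ge(\phi(q)/q)^9$. So \eqref{eq:hyp} holds for $a$ and $b$ with $O((q/\phi(q))^9\eta)$ in place of $\eta$. Take $\delta$ to be the asserted bound. If it exceeds $\delta_0$, use the trivial estimate instead.
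\end{proof}

Setting $f$ equal to $0$ on the integers not prime to $q$ does not change $\Ee(f;H)$, so the support condition is harmless.

\section{Proof of Theorem \ref{thm:EK}}

We assume \eqref{eq:range}. By monotonicity, it is enough to treat each fixed $t$.

\subsection{The count of prime divisors}
Fix a small $\delta>0$, put $z=X^{\delta^3}$, and let $\omega_z$ count the prime divisors up to $z$. Let $f_t(y)+\Phi(t)$ be the indicator of the condition
\[ \omega_z(y-1)\le\log_2X+t\sqrt{\log_2X}. \]
Then $f_t$ is real, bounded by $1$, and $(1,z)$-local.

\begin{lem}\label{lem:clt}
For $f_t$, we have $a(h)\to0$ and $b(\uu)\to0$ as $X\to\infty$, uniformly for $0<|h|\le H$ and for all $4$-clusters $\uu$.
\end{lem}

\begin{proof}
Consider $b(\uu)$. We may assume that all $h_{ij}$ are even, since otherwise the eight coordinates cannot all be odd. Let $9H<p\le z$. Then $p\nmid h_{ij}(h_{ij}-1)$ for $i\ne j$.

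The quadric $\Qq(p)$ has $p^2+p$ points and lies in the affine $3$-space $B_{12}-B_{21}=1$. On this space, $m_in_j=u_i^TBu_j$ is an affine function. Its linear part corresponds to the product of the two binary linear forms with coefficient vectors $u_i$ and $u_j$. The $u_i$ are pairwise independent modulo $p$. By unique factorization, different unordered pairs $\{i,j\}$, with $i=j$ allowed, give nonproportional linear parts.

For $i\ne j$, the functions $m_in_i$, $m_jn_j$, $m_in_j$ are affine coordinates. The plane $m_in_j=1$ cuts $\Qq(p)$ in the conic
\[ (m_in_i)(m_jn_j)=1-h_{ij}, \]
which has $p-1$ points and meets any line in at most two. It is disjoint from the plane $m_jn_i=1$. It has at most two points on each of the other planes $m_kn_l=1$, and on each plane $m_kn_k=0$.

So after conditioning, each of the eight events $p\mid m_in_j-1$, with $i-j$ odd, has probability $1/p+O(p^{-2})$. Any two of them occur together with probability $O(p^{-2})$. Different primes remain independent. The primes $p\le9H$ contribute $O(\log_3X)$ to the mean of each $\omega_z(m_in_j-1)$, and $\sum_{9H<p\le z}1/p=\log_2X+O_\delta(\log_3X)$. By the multidimensional central limit theorem for bounded independent summands, the eight variables
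\[ \frac{\omega_z(m_in_j-1)-\log_2X}{\sqrt{\log_2X}} \]
converge jointly to independent standard normal variables. This holds along any sequence of clusters. Since $b(\uu)$ is the mean of the product of the eight values $f_t(m_in_j-1)$, it tends to $0$ uniformly.

For $a(h)$, we may again take $h$ even. If $9H<p\le z$, the events $p\mid y-1$ and $p\mid y+h-1$ are disjoint, and each has conditional probability $1/(p-2)$. The same argument applies.
\end{proof}

Proposition \ref{prop:main} and \eqref{eq:root} now give $\Ee(f_t;H)\ll\delta+o(1)$ for each fixed $t$. For $X<p\le3X$, we have $0\le\omega(p-1)-\omega_z(p-1)\le2\delta^{-3}$. So for large $X$,
\begin{equation}\label{eq:sandwich}
f_{t-\delta}(p)+\Phi(t-\delta)\le I_t(p)\le f_t(p)+\Phi(t).
\end{equation}
Hence $\Ee(I_t-\Phi(t);H)\ll\delta+o(1)$. Letting $\delta\to0$ proves the theorem for $\omega$.

\subsection{The count-of-divisors function}
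Let $\varrho$ count prime factors with multiplicity, so that $\omega\le\log\tau/\log2\le\varrho$. We have
\[ \sum_{p\le3X}\big(\varrho(p-1)-\omega(p-1)\big)\ll X/L. \]
This follows by applying the Brun--Titchmarsh inequality to the proper prime powers up to $\sqrt X$, and the trivial bound to the larger ones. So $\varrho(p-1)-\omega(p-1)\le\log_3X$ for all but $o(X/L)$ primes $p\le3X$. Outside this set, \eqref{eq:sandwich} also holds for $f=\log\tau/\log2$. By \eqref{eq:trivial}, the exceptional primes contribute $o(1)$. This completes the proof of Theorem \ref{thm:EK}.

\section{Sums of digits of primes}

In this section, constants may depend on $g$. For a function $F$ on a finite abelian group, put $\Delta_hF(x)=F(x+h)\overline{F(x)}$. The Gowers norms are defined by
\[ \|F\|_{U^k}^{2^k}=\E_{x,h_1,\dots,h_k}\Delta_{h_1}\cdots\Delta_{h_k}F(x). \]
We use their monotonicity in $k$ and the Gowers--Cauchy--Schwarz inequality; see \cite[\S11.1]{TV}.

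\subsection{Gowers norms}
Estimates like the first one below are known \cite{konieczny,MS}. We include a short proof.

\begin{lem}\label{lem:gowers}
Define $F$ on $\Z/g^\lambda\Z$ by $F(x)=e(\theta s_g(x))$ for $0\le x<g^\lambda$.
\begin{enumerate}
\item[(i)] We have $\|F\|_{U^4}\ll\exp(-c\lambda\|(g-1)\theta\|^2)$.
\item[(ii)] For fixed $T$, we have $\|F-\E F\|_{U^4}\to0$ as $\lambda\to\infty$, uniformly for $|\theta|\le T/\sqrt\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $x,h_1,\dots,h_4$ at random modulo $g^\lambda$. For $v\in\{0,1\}^4$, let $S_v$ be the digit sum of $(x+v\cdot h)\bmod g^\lambda$. No carry in these additions exceeds $4$.

(i) Divide the digit positions into $\lfloor\lambda/8\rfloor$ groups of eight, ignoring any left over, and number the positions in a group $0,\dots,7$ from the bottom. Call a group \emph{special} if it is in one of two states. In the first, all digits of all five numbers vanish. In the second, $h_i$ has digit $1$ in position $i+2$, the number $x$ has digits $g-1,g-2,g-2,g-2$ in positions $3,4,5,6$, and all other digits vanish.

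In both states the incoming carry is absorbed in positions $0,1,2$, and no carry leaves the group. In the second state, the number of carries out of positions $3,\dots,6$ is
\[ v_1+v_1v_2+v_1v_2v_3+v_1v_2v_3v_4. \]
Each of these lowers the digit sum by $g-1$. An alternating sum over $v$ annihilates monomials of degree below $4$. So switching a group from the first state to the second changes $\sum_v(-1)^{|v|}S_v$ by exactly $-(g-1)$, whatever the other digits are.

Condition on everything except the states of the special groups. Each such group then gives a factor of modulus $|\cos\pi(g-1)\theta|$. The groups are special independently with probability $2g^{-40}$, so
\[ \|F\|_{U^4}^{16}\le\big(1-2g^{-40}(1-|\cos\pi(g-1)\theta|)\big)^{\lfloor\lambda/8\rfloor}. \]

(ii) Divide the positions into $\lceil\lambda^{1/3}\rceil$ groups of nearly equal length, and suppress the carries between groups. Adding a number at most $4$ to a uniformly random string of digits changes its digit sum by $O(1)$ on average. So each $S_v$ changes by $O(\lambda^{1/3})$ on average.

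The modified vector $(S_v)_v$ is a sum of independent vectors, one for each group. For a group of length $r$ and for $v\ne v'$, the residues of $x+v\cdot h$ and $x+v'\cdot h$ formed from that group are independent and uniform modulo $g^r$. Thus the coordinates of each summand are uncorrelated, with variance $\sigma_g^2r$ and centered fourth moment $O(r^2)$. By Lyapunov's theorem, the sixteen variables $(S_v-\mu_g\lambda)/\sqrt\lambda$ converge jointly to independent normal variables. Hence the mean of the product defining $\|F-\E F\|_{U^4}^{16}$ tends to $0$, uniformly for bounded $\theta\sqrt\lambda$.
\end{proof}

\subsection{Cancellation from a block of digits}
The next proposition shows that one Gowers-uniform block of digits produces cancellation, however the function depends on the lower digits.

\begin{prop}\label{prop:digits}
Let $q_1,q_2>1$ be powers of $g$ with $q_2\mid q_1$, and suppose that $q=(g-1)q_1q_2\le e^{\sqrt L}$. Let
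\[ f(y)=f_1(y)F(\lfloor y/q_1\rfloor), \]
where $f_1$ has period $(g-1)q_1$, $F$ has period $q_2$, and both are bounded by $1$. If $L^2\le H\le e^{\sqrt L}$ and $J\ge\max\{1,q_1q_2/H\}$, then
\[ \Ee(f;H)\ll\big(J\|F\|_{U^4}+L^2/H+1/L\big)^c. \]
\end{prop}

\begin{proof}
We may assume that $f_1$ vanishes on the integers not prime to $q$, and that $0<J\|F\|_{U^4}<1$. Put $q'=(g-1)q_1$. For fixed $y$ and $h$, as a function of $t$,
\begin{equation}\label{eq:carry}
f(y+h+q't)\overline{f(y+q't)}=\zeta\cdot\Delta_{h'}F\big(\lfloor y/q_1\rfloor+(g-1)t\big),
\end{equation}
where $|\zeta|\le1$ and $h'$ is $\lfloor h/q_1\rfloor$ or $\lfloor h/q_1\rfloor+1$. Let $\nu(h)$ be the larger of the two values of $\|\Delta_{h'}F\|_{U^3}$. As $h$ runs over $[-8H,8H]$, each $h'\bmod q_2$ arises $O(JH/q_2)$ times. So H\"older's inequality gives
\begin{equation}\label{eq:nu}
\sum_{|h|\le8H}\nu(h)\ll JH\|F\|_{U^4}.
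\end{equation}
Averaging \eqref{eq:carry} over $t$ shows that $|a_0(h)|\le\nu(h)$.

To estimate $b_0(\uu)$, multiply $\gamma$ on the left by $\left(\begin{smallmatrix}1&q't'\\q't&1\end{smallmatrix}\right)$ and average over $t,t'\bmod q_2$. This matrix lies in $\SL_2(\Z/q\Z)$, because $q\mid q'^2$. Modulo $q$, both $m_in_j$ and $m_jn_i$ increase by $q'\lambda_{ij}$, where
\[ \lambda_{ij}(t,t')=tm_im_j+t'n_in_j. \]
We need only consider those $\gamma$ for which all eight coordinates are units. By \eqref{eq:carry}, the inner average has the form
\[ I(\gamma)=\E_{t,t'}\,G(\lambda_{12})G_1(\lambda_{23})G_2(\lambda_{34})G_3(\lambda_{41}), \]
where all four functions are bounded by $1$ and $\|G\|_{U^3}\le\nu(h_{12})$.

The form $\lambda_{ij}$ vanishes at $(n_in_j,-m_im_j)$. For $ij=23,34,41$, the values of $\lambda_{12}$ at these three vectors are
\[ D_1=m_2n_2h_{13},\qquad D_2=m_1m_2n_3n_4-n_1n_2m_3m_4,\qquad D_3=m_1n_1h_{24}. \]
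Shift $(t,t')$ by independent multiples of the three vectors, and use Cauchy--Schwarz three times to remove $G_1,G_2,G_3$. With $d_i=\gcd(D_i,q_2)$, this gives
\[ |I(\gamma)|^8\le\E_{x,k_1,k_2,k_3}\Delta_{D_1k_1}\Delta_{D_2k_2}\Delta_{D_3k_3}G(x)\le d_1d_2d_3\|G\|_{U^3}^8. \]
For the second inequality, use additive characters to detect that the $i$th increment is a multiple of $d_i$. Each of the $d_1d_2d_3$ resulting averages is a Gowers inner product of copies of $G$ multiplied by characters, and such multiplication preserves the $U^3$ norm. Thus, for any $Z\ge1$,
\begin{equation}\label{eq:Ibound}
|I(\gamma)|\le Z\nu(h_{12})\quad\text{unless some }d_i>Z.
\end{equation}

If $d_i>Z$, then $p^j\mid D_i$ for some $p\mid g$, where $p^j$ is the least power of $p$ that is at least $Z^{1/g}$. For $i=1,3$, this restricts $\uu$ to $O(MNH^3p^{-j})$ clusters, by \eqref{eq:root}. For $i=2$, we use the identity
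\[ D_2=h_{24}m_3n_1+h_{13}m_4n_2+h_{13}h_{24}. \]
Multiply $\gamma$ on the right by the transvection $u\mapsto u+k\det(u_1,u)u_1$. This preserves Haar measure and adds $kh_{1i}(m_1,n_1)$ to $(m_i,n_i)$. It turns $D_2$ into a quadratic polynomial in $k$ with leading coefficient $h_{12}h_{13}h_{14}m_1n_1$.

By \eqref{eq:root}, the $p$-adic valuation of $h_{12}h_{13}h_{14}$ is less than $j/2$ for all but $O(MNH^3p^{-j/6})$ clusters. Suppose this holds and $p\nmid m_1n_1$. Then $p^j\mid D_2$ forces $k$ to lie within $p$-adic distance $p^{-j/4}$ of one of the two roots of the quadratic. This has probability at most $2p^{-j/4}$.

Combining these bounds with \eqref{eq:root}, \eqref{eq:nu}, and \eqref{eq:Ibound}, we obtain \eqref{eq:hyp} for $a_0$ and $b_0$ with
\[ \eta\ll ZJ\|F\|_{U^4}+Z^{-1/(6g)}. \]
Choose $Z=(J\|F\|_{U^4})^{-1/2}$ and apply Corollary \ref{cor:periodic}, noting that $q/\phi(q)\ll1$.
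\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gelfond}]
Assume \eqref{eq:range}. Put $J=L^{c_1\|(g-1)\theta\|^2}$ for a small $c_1>0$, and let $\lambda$ be the least integer with $g^{2\lambda}\ge JH$. Then $\lambda\gg\log L$. So Lemma \ref{lem:gowers}(i) gives $\|F\|_{U^4}\ll J^{-2}$, if $c_1$ is small enough. Proposition \ref{prop:digits}, with $q_1=q_2=g^\lambda$ and with $g^2J$ in place of $J$, shows that $f(y)=e(\theta s_g(y\bmod g^{2\lambda}))$ satisfies
\[ \Ee(f;H)\ll(1/J+L^2/H+1/L)^c. \]
On an interval $(x,x+H]$ containing no multiple of $g^{2\lambda}$, the function $e(\theta s_g)$ is a constant multiple of $f$. The remaining $x$ have measure $O(X/J)$, and so contribute $O(J^{-1/2})$.
\end{proof}

\subsection{The local limit theorem}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Constants may now depend on $\epsilon$ and $A$ as well, and $R\asymp\log L$. Write $I_k=[kq,(k+1)q)$ and $S(y)=s_g(y\bmod q)$, and put
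\[ \Ee^*(f):=\frac LX\sum_k\Big|\sum_{p\in I_k}f(p)\Big|. \]
Let $H=q/J\ge L$, with $J\ge2$. Then $H\sum_{p\in I_k}f(p)$ is the integral over $x$ of the sum over $I_k\cap(x,x+H]$. The $x$ whose interval crosses the end of a block have measure $O(X/J)$. Hence, for bounded $f$,
\begin{equation}\label{eq:blocks}
\Ee^*(f)\le\Ee(f;q/J)+O(J^{-1/2}).
\end{equation}

By orthogonality,
\[ \pi_k(\ell)=\sum_{j\bmod g-1}\int_{|\beta|\le\frac1{2(g-1)}}\sum_{p\in I_k}e\Big(\Big(\frac j{g-1}+\beta\Big)(S(p)-\ell)\Big)\diff\beta. \]
Let $D(\beta)=g^{-1}\sum_{d=0}^{g-1}e(\beta d)$. On $I_k$ we have $S(p)\equiv p-k\pmod{g-1}$. So replacing $e(\beta S(p))$ by $D(\beta)^R$ turns the right side into
\[ (g-1)\pi_k^*(\ell)\int_{|\beta|\le\frac1{2(g-1)}}D(\beta)^Re(-\beta\ell)\diff\beta. \]
We have $|D(\beta)|\le e^{-c\beta^2}$ for $|\beta|\le1/2$. By the local limit theorem for independent digits, the last integral is the Gaussian density in the theorem, up to $o(R^{-1/2})$ uniformly in $\ell$. It therefore suffices to show, for each $j$, that
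\begin{equation}\label{eq:goal}
\int_{|\beta|\le\frac1{2(g-1)}}\Ee^*(f_\beta)\diff\beta=o(R^{-1/2}),\qquad f_\beta(y):=e\Big(\frac{jy}{g-1}\Big)\big(e(\beta S(y))-D(\beta)^R\big).
\end{equation}

On each block, $e(jy/(g-1)+\beta S(y))$ is a constant multiple of $e(\theta s_g(y))$, where $\theta=j/(g-1)+\beta$. Theorem \ref{thm:gelfond} and \eqref{eq:blocks}, with $J=L^{\epsilon/2}$, give $\Ee^*(f_\beta)\ll L^{-c}+e^{-c\beta^2R}$. So for fixed $T\ge1$, the range $|\beta|>T/\sqrt R$ contributes $O(L^{-c}+e^{-cT^2}R^{-1/2})$ to \eqref{eq:goal}. It remains to prove that $\Ee^*(f_\beta)\to0$ uniformly for $|\beta|\le T/\sqrt R$.

Fix a large integer $J$. Divide the $R$ digit positions into $J$ consecutive groups of lengths $\lambda_1,\dots,\lambda_J$, starting from the bottom, with $\lambda_i=\lfloor R/J\rfloor$ for $i\ge2$. Let $S_i$ be the digit sum in the $i$th group. Then
\[ e(\beta S)-D(\beta)^R=\sum_{i=1}^Je\big(\beta(S_1+\dots+S_{i-1})\big)\big(e(\beta S_i)-D(\beta)^{\lambda_i}\big)D(\beta)^{\lambda_{i+1}+\dots+\lambda_J}. \]
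For $i\ge2$, half of the corresponding term of $f_\beta$ has the form required in Proposition \ref{prop:digits}, with $q_1=g^{\lambda_1+\dots+\lambda_{i-1}}$ and $q_2=g^{\lambda_i}$. By Lemma \ref{lem:gowers}(ii), it contributes $o(1)$ to $\Ee(f_\beta;q/J)$.

The term $i=1$ is $O(|\beta|(|S_1-\mu_g\lambda_1|+\sqrt{\lambda_1}))$. By \eqref{eq:trivial} and the Brun--Titchmarsh inequality modulo $g^{\lambda_1}$, it contributes $O(|\beta|\sqrt{\lambda_1})=O(TJ^{-1/2})$. Now \eqref{eq:blocks} gives $\Ee^*(f_\beta)\ll TJ^{-1/2}+o(1)$. Letting first $J$ and then $T$ tend to infinity proves \eqref{eq:goal}.
\end{proof}

\section{General periodic functions}

We prove Theorem \ref{thm:periodic} by applying Corollary \ref{cor:periodic} with $H=q$. We assume that $f$ vanishes on the integers not prime to $q$. Let $Q=qd$ be one of the moduli in the hypothesis, and put
\[ F(\chi,\xi):=\frac1Q\sum_{y\bmod Q}f(y)\chi(y)e(\xi y/Q),\qquad\text{so that }|F(\chi,\xi)|\le q^{-\epsilon}. \]
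Take $d=1$ and let $\chi_0$ be principal. By Parseval's identity, the mean of $|a_0(h)|^2$ over $h\bmod q$ is $\sum_\xi|F(\chi_0,\xi)|^4\le q^{-2\epsilon}$. So it remains to estimate $b_0$.

\subsection{An auxiliary estimate}
For a $2\times2$ matrix $Y$ modulo $Q$, put
\[ G(Y):=f(Y_{11})\overline{f(Y_{12})f(Y_{21})}f(Y_{22})\one_{\det Y\equiv0\ (\mathrm{mod}\ Q)}. \]
Let $\widehat G(\Xi)=\sum_YG(Y)e(\Xi\cdot Y/Q)$, where the dot is the entrywise scalar product.

\begin{lem}\label{lem:energy}
We have $\sum_{\Xi\bmod Q}|\widehat G(\Xi)|^4\le Q^{16}\phi(Q)^{-4}\tau(Q)q^{-2\epsilon}$.
\end{lem}

\begin{proof}
Detecting the determinant condition by characters gives
\[ \widehat G(\Xi)=\frac{Q^4}{\phi(Q)}\sum_\chi F(\chi,\Xi_{11})F(\chi,\Xi_{22})\overline{F(\chi,-\Xi_{12})F(\chi,-\Xi_{21})}. \]
So the sum in the lemma equals $Q^{16}\phi(Q)^{-4}\sum_{\chi_1,\dots,\chi_4}|T|^4$, where
\[ T=\sum_\xi F(\chi_1,\xi)F(\chi_2,\xi)\overline{F(\chi_3,\xi)F(\chi_4,\xi)}. \]
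Let $\Pi$ be the matrix with entries $\Pi(\chi,\xi)=|F(\chi,\xi)|^2$. Its row and column sums are at most $1$, so its operator norm is at most $1$. Insert the definition of $F(\chi_4,\xi)$ into $T$. Orthogonality, first of the multiplicative and then of the additive characters, gives
\[ \sum_{\chi_4}|T|^2\le\sum_\xi\Pi(\chi_1,\xi)\Pi(\chi_2,\xi)\Pi(\chi_3,\xi). \]
The entries of $S=\Pi^T\Pi$ lie in $[0,q^{-2\epsilon}]$. Squaring the last display and summing, we find that
\[ \sum_{\chi_1,\dots,\chi_4}|T|^4\le\sum_{\xi,\xi'}S(\xi,\xi')^3\le q^{-2\epsilon}\sum_{\xi,\xi'}S(\xi,\xi')^2\le q^{-2\epsilon}\sum_{\chi,\xi}|F(\chi,\xi)|^4. \]
The final sum is at most $Q^{-2}$ times the number of solutions of $y_1+y_2\equiv y_3+y_4$ and $y_1y_2\equiv y_3y_4$ modulo $Q$. These congruences force $(y_1-y_3)(y_2-y_3)\equiv0$. So there are at most $Q^2\tau(Q)$ solutions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:periodic}}
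Given a $4$-cluster, let $U=(u_1\ u_3)$, $U'=(u_2\ u_4)$, and $W=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Put
\[ \mathbf h:=U^TWU'=\begin{pmatrix}h_{12}&h_{14}\\h_{32}&h_{34}\end{pmatrix},\qquad\text{so that }\det\mathbf h=h_{13}h_{24}\ne0. \]
Let $d$ be the largest divisor of $\det\mathbf h$ composed of primes dividing $q$, and let $Z=q^{\epsilon/20}$. Call the cluster \emph{good} if
\[ d\le Z,\qquad|h_{12}|\ge q/Z,\qquad\gcd(h_{12},h_{13})\le Z. \]
The reciprocals of the integers above $Z^{1/2}$ composed of primes dividing $q$ have sum at most $Z^{-1/4}\prod_{p\mid q}(1-p^{-1/2})^{-1}=Z^{-1/4}q^{o(1)}$. So by \eqref{eq:root}, all but $MNq^{3+o(1)}Z^{-1/4}$ clusters are good.

We next count the good clusters with a given $\mathbf h$. There are $q^{o(1)}$ choices of the divisor $h_{13}$ of $\det\mathbf h$. The shape satisfies
\[ k_2h_{13}-k_3h_{12}=h_{23},\qquad k_3h_{14}-k_4h_{13}=h_{34},\qquad|k_2|\le|h_{12}|+2. \]
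This leaves $O(Z)$ choices of $k_2$, and then determines $k_3$ and $k_4$. For each shape there are $O(M)$ choices of $m$, $O(M/|h_{12}|)$ choices of $m^*$, and $O(N/M)$ bottom rows. Hence
\begin{equation}\label{eq:hcount}
\text{at most $MNZ^2q^{-1+o(1)}$ good clusters have a given $\mathbf h$.}
\end{equation}

Fix a good cluster and put $Q=qd$. Choose $B$ uniformly among the matrices modulo $Q$ whose reduction lies in $\Qq(q)$, and set $Y=U^TBU'$. By \eqref{eq:quadric}, the entries of $Y$ and $Y-\mathbf h$ modulo $q$ are distributed as the products $m_in_j$ and $m_jn_i$, with $i$ odd and $j$ even.

The equations of $\Qq(q)$ are equivalent to $\det B\equiv\det(B-W)\equiv0\pmod q$. Since $\det\mathbf h$ is $d$ times a unit modulo $Q$, they are also equivalent to
\begin{equation}\label{eq:fibre}
\det Y\equiv\det(Y-\mathbf h)\equiv0\pmod Q.
\end{equation}
Thus $Y$ is uniform on the solutions of \eqref{eq:fibre} in the image $\Gamma$ of the homomorphism $B\mapsto U^TBU'$. The kernel of this map consists of matrices divisible by $q$, so there are at least $\#\Qq(q)\ge q^2$ such solutions. Also $\Gamma$ contains all multiples of $d$, so its indicator is an average of characters $e(\Theta\cdot Y/d)$. It follows that
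\begin{equation}\label{eq:b0}
|b_0(\uu)|\le q^{-2}\sum_{\Theta\bmod d}|C_{d,\Theta}(\mathbf h)|,\qquad C_{d,\Theta}(\mathbf h):=\sum_{Y\bmod Q}G(Y)\overline{G(Y-\mathbf h)}\,e(\Theta\cdot Y/d).
\end{equation}
By Cauchy--Schwarz, Parseval's identity, and Lemma \ref{lem:energy},
\[ \sum_{\mathbf h\bmod Q}|C_{d,\Theta}(\mathbf h)|\le Q^2\Big(Q^{-4}\sum_\Xi|\widehat G(\Xi)|^4\Big)^{1/2}\le Z^6q^{6-\epsilon+o(1)}. \]
There are at most $Z^5$ pairs $(d,\Theta)$, and each class modulo $Q$ contains $O(1)$ of our matrices $\mathbf h$. So \eqref{eq:hcount} and \eqref{eq:b0} give
\[ \sum_{\uu}|b_0(\uu)|\le MNq^{3+o(1)}\big(Z^{-1/4}+Z^{13}q^{-\epsilon}\big)\ll_\epsilon MNq^{3-\epsilon/100}. \]
Since $q\ge L^{2+\epsilon}$, Corollary \ref{cor:periodic} completes the proof. \qed

\end{document}
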